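\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem*{dichotomy}{Dichotomy}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\T}{\Theta}
\newcommand{\te}{\theta}
\newcommand{\vt}{\vartheta}
\newcommand{\e}{\epsilon}
\newcommand{\Fp}{\overline{\mathbb F}_p}
\newcommand{\cExt}{\mathcal{E}xt}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title{Characterizing Jacobians via flexes over an arbitrary base}
\author{Claude}
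\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an indecomposable principally polarized abelian scheme, over any base, is the Jacobian of a smooth family of curves as soon as its Kummer variety has one flex or one trisecant. Characteristic two is allowed, and the base may have nilpotents. As a consequence, the flex equations define over $\mathbb Z$ a stack isomorphic to $\mathcal M_{g,2}$. We also show that, for any ample line bundle $L$ on an abelian variety over an algebraically closed field, the system $|L^2|$ has a flex if and only if a Jacobian splits off as a polarized factor.
\end{abstract}

\maketitle

\section*{Introduction}

Let $(X,\T)$ be a complex principally polarized abelian variety of dimension $g\ge2$, with theta function $\te$. Given vectors $U\ne0$, $V$ in $\mathbb C^g$ and a point $a\in X\setminus\{0\}$, one may ask whether the heat equation
\begin{equation}\label{heat}
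(\partial_x^2-\partial_y+u)\psi=0
\end{equation}
is solved by
\[
u=2\partial_x^2\log\te(xU+yV+z),\qquad
\psi=e^{Ax+By}\,\frac{\te(xU+yV+a+z)}{\te(xU+yV+z)} .
\]
Put $\zeta(\e)=\e U-\frac12\e^2V$. After clearing denominators, \eqref{heat} says that the coefficient of $\e^2$ in
\begin{equation}\label{bilinear}
(1+c_1\e+c_2\e^2)\;\te(z+a+\zeta(\e))\;\te(z-\zeta(\e))
\end{equation}
vanishes identically in $z$, where $c_1=A$ and $2c_2=A^2-B$. Geometrically, if $2b=a$, the Kummer map $\kappa:X\to|2\T|^*$ sends the second order germ $b+\zeta(\e)$ into a line. In other words, $\kappa(b)$ is a flex.

This condition makes sense over any scheme $S$. Let $X\to S$ be a principally polarized abelian scheme. Locally for the fppf topology, the polarization is represented by a symmetric line bundle $\cL=\cO(\T)$. We write $\cL_x$ for its pull-back under translation by $x$. Let $Y\subset X$ be finite and locally free of degree three over $S$, and let $\sigma\in X(S)$ be the sum of its points. We assume that $Y$ is \emph{curvilinear}, that is, its geometric fibres have embedding dimension at most one. Following Welters \cite{W}, let $V_Y\subset X$ be the scheme of points $x$ at which
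\begin{equation}\label{restr}
H^0(X,\cL\otimes\cL_x)\longrightarrow H^0(Y,\cL\otimes\cL_x)
\end{equation}
fails to be surjective. It is defined by the $3\times3$ minors of \eqref{restr}, and it does not depend on the choice of $\cL$. A point $x=2b$ lies in $V_Y$ when $\kappa$ maps $b+Y$ into a line. We set
\[
C_Y=V_Y+\sigma .
\]
One always has $Y\subset C_Y$. If $Y$ consists of three distinct points, the points of $C_Y\setminus Y$ give trisecants. If $Y$ is a second order germ at the origin, they give flexes. In the latter case, over $\mathbb C$, the KP equation for $\te$ says that $C_Y$ contains a third order germ extending $Y$ \cite{AD}.

On a Jacobian, Fay's identity \cite{F} produces a curve of trisecants. Gunning \cite{G} and Welters \cite{W} showed that the existence of such a curve characterizes Jacobians, and Welters conjectured that a single trisecant is enough. Shiota \cite{S} had proved the most degenerate form of this statement, Novikov's conjecture on the KP equation, by 1986. Arbarello, Krichever and Marini \cite{AKM} proved the case of a flex when the closure of the group generated by $a$ is irreducible. Krichever removed this hypothesis \cite{K1} and then settled the whole conjecture \cite{K2}. His theorem reads as follows.

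\smallskip
{\sl An indecomposable complex principally polarized abelian variety is a Jacobian if and only if $C_Y$ has a point outside $Y$ for some curvilinear $Y$ of length three.}
\smallskip

\noindent
Debarre \cite{D} gave algebraic proofs under a hypothesis on the codimension of an intersection of translates of $\T$. For flexes, degenerate trisecants and the KP equation, Arbarello, Codogni and Pareschi \cite{ACP} removed that hypothesis. Their argument relies on a theorem on base loci, recently proved with Hodge modules by Huang and Jiang \cite{HJ} and by Meng and Popa \cite{MP}.

These results are statements about the complex points of the moduli space. Here we prove the corresponding statement for schemes over $\mathbb Z$.

\begin{theorem}\label{main}
Let $S$ be any scheme, and let $X\to S$ be a principally polarized abelian scheme of relative dimension $g\ge2$ with indecomposable geometric fibres. Let $Y\subset X$ be a curvilinear closed subscheme, finite and locally free of degree three over $S$. The following conditions are equivalent, where ``locally'' refers to the fppf topology of $S$.
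\begin{enumerate}
\item[(a)] Locally, $C_Y$ has a section disjoint from $Y$.
\item[(b)] Locally, $C_Y$ contains a closed subscheme which is finite and locally free of degree four over $S$.
\item[(c)] $C_Y\to S$ is a smooth proper curve of genus $g$, and its inclusion in $X$ induces an isomorphism $J(C_Y)\cong X$ of principally polarized abelian schemes.
\item[(d)] Locally, $Y$ lies on a smooth proper curve $C\subset X$ whose inclusion induces an isomorphism $J(C)\cong X$ of principally polarized abelian schemes.
\end{enumerate}
When they hold, the curve $C$ in {\rm(d)} is $C_Y$.
\end{theorem}

Over an algebraically closed field, condition (b) just says that $C_Y\neq Y$ as schemes. Thus the conjectures of Welters and Novikov hold in every characteristic, two included. Taking $S$ non-reduced, one finds that the equations also give the correct scheme structure. Let $\mathcal F_g$ be the stack over $\mathbb Z$ of triples $(X,Y,a)$, where $X$ is as in Theorem~\ref{main}, $Y$ is a second order germ at the origin, and $a$ is a section of $V_Y$ disjoint from the zero section.

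\begin{corollary}\label{stack}
The map $(C,p,q)\mapsto(J(C),\,3p,\,q)$, with $C$ embedded in $J(C)$ so that $p=0$, is an isomorphism $\mathcal M_{g,2}\cong\mathcal F_g$. In particular $\mathcal F_g$ is smooth over $\mathbb Z$, of relative dimension $3g-1$.
\end{corollary}

Over a field, the polarization need be neither principal nor indecomposable.

\begin{corollary}\label{any}
Let $L$ be an ample line bundle on an abelian variety $A$ over an algebraically closed field. The map defined by $|L^2|$ embeds some subscheme of length three in a line if and only if the Jacobian of a curve of positive genus is a polarized direct factor of $(A,L)$. In that case the subscheme can be taken to be supported at one point.
\end{corollary}

The substance of the theorem is the implication (b)$\Rightarrow$(c), which we reduce to the case of residue field $\Fp$. We regard a point of $C_Y$ as a syzygy of three theta functions, and we show that such a syzygy is unobstructed. As in \cite{D,Ma,AKM}, an obstruction would be supported on a translation-invariant subscheme of codimension two. The new point is the way we exclude these subschemes, using only that second order theta functions are even. Evenness in families is also a key input of \cite{HJ,MP}, where it serves a different purpose. The use of the Frobenius trace in Lemma~\ref{nonvan} follows Keeler \cite{Ke} and Hacon \cite{H}. A related infinitesimal statement, for the loci $W_d$ of complex non-hyperelliptic curves, is due to Lombardi and Tirabassi \cite{LT}. We use none of the earlier characterizations of Jacobians.

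\section{Translation-invariant components}\label{S1}

Unless another base is specified, $X$ is an indecomposable principally polarized abelian variety of dimension $g\ge2$ over an algebraically closed field $k$. Indecomposability is equivalent to $\T$ being integral. For a $T$-valued point $a$ we write
\[
\te_a(z)=\te(z+a),\qquad P_a=\cL_a\otimes\cL^{-1}.
\]
Isomorphisms between line bundles on $X_T$ are understood locally on $T$. We use the standard theory of abelian varieties \cite{Mum,Muk}, and in particular the following three facts.

\begin{enumerate}
\item[(A)] The products $\te_z\te_{x-z}$, for $z\in X(k)$, span $H^0(\cL\otimes\cL_x)$. Indeed, a functional $c$ on this space is a morphism $\cL_x\to\cL^{-1}[g]$. Its Fourier--Mukai transform is a map of line bundles with values $c(\te_z\te_{x-z})$, and the transform is faithful.
\item[(B)] Every section of $P_a$ on $X_T$ is killed by the ideal of the subscheme $\{a=0\}$ of $T$ \cite[\S13]{Mum}.
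\item[(C)] Suppose a section of a vector bundle $E$ on a smooth variety has zero scheme $\Sigma$ of codimension at least two. Then the Koszul complex $0\to\cO\to E\to\Lambda^2E\to\Lambda^3E$ is exact at $\cO$ and at $E$. Its cohomology at $\Lambda^2E$ is $\cExt^2(\cO_\Sigma,\cO)$, all of whose associated points have codimension two.
\end{enumerate}

\begin{lemma}\label{even}
Let $T$ be a $k$-scheme and $a\in X(T)$. The involution $z\mapsto-z-a$ of $X_T$ lifts to $\cL\otimes\cL_a$ in such a way as to fix every section.
\end{lemma}

\begin{proof}
By base change we may take $T=X$ and $a$ the universal point. The symmetry of $\cL$ gives a lift which fixes $\te\te_a$. On the fibre over $a\in X(k)$, each product $\te_z\te_{a-z}$ is an eigenvector, because its divisor is invariant. There are finitely many eigenvalues and $X$ is irreducible, so the eigenvalue does not depend on $z$. By (A) the lift acts trivially on each fibre of the direct image. As $T$ is reduced, it acts trivially.
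\end{proof}

Over any base $T$, let $Y\subset X_T$ be finite and locally free of degree $d$. Pull $\cL$ back under the addition map $m:X\times Y\to X$, and let $\cA_Y$ be the direct image on the first factor. This is a vector bundle of rank $d$. The function $\te(z+y)$ is a section $s_Y$ of it, with zero scheme
\[
\T_Y=\{z\mid z+Y\subset\T\}.
\]
The sum $\sigma(Y)$ is characterized by $\det\cA_Y\cong\cL^d\otimes P_{\sigma(Y)}$. If $Y$ is curvilinear, it is locally a divisor in an affine line. So a point $y\in Y(T)$ has a residual subscheme $D$ of degree $d-1$, and
\begin{equation}\label{resid}
0\to\cL_y\to\cA_Y\to\cA_D\to0,\qquad\sigma(Y)=\sigma(D)+y .
\end{equation}
For $d=2$ this shows that $y\mapsto\sigma(Y)-y$ maps $Y$ to itself.

If $D\subset X$ has length two, then $\T_D$ has codimension two. Otherwise the integral divisor $\T$ would be invariant under a non-zero point of $X(k)$ or of $X(k[\e]/\e^2)$, which is impossible for a principal polarization.

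From now on $Y$ is curvilinear of degree three. We write $\cA,s,\sigma$ for $\cA_Y,s_Y,\sigma(Y)$, and we consider the sheaf of syzygies
\[
\cS=\ker\big(s\wedge\,\cdot\,:\Lambda^2\cA\to\Lambda^3\cA\big).
\]
Over $k$ it is reflexive of rank two, with determinant $\cL^3\otimes P_\sigma$. By (C) there is an exact sequence
\begin{equation}\label{kos}
0\to\cO\xrightarrow{\ s\ }\cA\xrightarrow{\ s\wedge\ }\cS\to\cW\to0,\qquad\cW=\cExt^2(\cO_{\T_Y},\cO).
\end{equation}

\begin{dichotomy}
Let $k=\Fp$. At least one of the following holds.
\begin{enumerate}
\item[(I)] For every closed subscheme $Z\subset\T_Y$, the natural map $H^1(X,\cO)\to\Ext^1(I_Z,\cO)$ is bijective.
\item[(II)] There are a non-zero abelian subvariety $B\subset X$ and a saturated invertible subsheaf $\cD\subset\cS$ such that $t_b^*\cD\cong\cD\otimes P_b^2$ for all $b\in B(k)$.
\end{enumerate}
\end{dichotomy}

The proof needs the following lemma, which we establish at the end of the section.

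\begin{lemma}\label{nonvan}
Let $k$ have characteristic $p>0$, and let $W\subsetneq X$ be an integral closed subscheme with dualizing sheaf $\omega_W$. Then $H^0(W,\omega_W\otimes P_a)\ne0$ for infinitely many $a\in X(k)$.
\end{lemma}

\begin{proof}[Proof of the Dichotomy]
We may translate $Y$ so that $0\in Y$. Assume that (I) fails.

\smallskip\noindent
\emph{Step 1: a section of $\cS$ with non-zero class in $\cW$.}
Let $I$ be the ideal of $\T_Y$. A sheaf supported in codimension at least two has no $\Ext^1$ with $\cO$. Hence the maps $H^1(\cO)\to\Ext^1(I_Z,\cO)\to\Ext^1(I,\cO)$ are injective, and some $\xi\in\Ext^1(I,\cO)$ does not come from $H^1(\cO)$.

The image of $\xi$ in $\Ext^1(I,\cA)$ is locally zero, because $I$ kills $\cExt^1(I,\cO)$. It is therefore zero, since $H^1(\cA)=0$. So $\xi$ is the coboundary of a map $I\to\cA/\cO\subset\cS$. As $\cS$ is reflexive, this map extends to a section $\beta\in H^0(\cS)$. If $\beta$ were a section of $\cA/\cO$, then $\xi$ would come from $H^1(\cO)$. Thus the class of $\beta$ in $\cW$ is not zero. Its annihilator defines a non-empty subscheme $W\subset\T_Y$ of pure codimension two.

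\smallskip\noindent
\emph{Step 2: $W$ is invariant under translation by $Y$.}
Work over $T=Y$, with the tautological point $y$ and its residual $D$. Let $\beta_D$ be the image of $\beta$ in
\[
\Lambda^2\cA_D\cong\cL\otimes\cL_{\sigma(D)} .
\]
In a local frame adapted to \eqref{resid} we have $s=(f_1,f_2,f_3)$, where $f_1,f_2$ is a regular sequence defining $\T_D$. The section $\beta$ is a relation $\sum b_if_i=0$, with $b_3=\beta_D$. Such a relation is a combination of Koszul relations exactly when $b_3\in(f_1,f_2)$. Since $X_T\to X$ is flat, the ideal of $W_T$ is therefore
\[
\big(I_{\T_D}:\beta_D\big).
\]
The involution $z\mapsto-z-\sigma(D)$ preserves $\T_D$, because $\T$ is symmetric and $\sigma(D)-D=D$. It preserves $\beta_D$ by Lemma~\ref{even}. So it preserves $W_T$, that is, $W_T=y-\sigma-W_T$. Setting $y=0$ gives $W=-\sigma-W$, and hence $W_T+y=W_T$.

Thus $Y$ lies in the scheme-theoretic stabilizer of $W$. As $k=\Fp$, we have $Y\subset X[n]$ for some $n$. Let $H$ be the intersection of $X[n]$ with the stabilizer. It is a finite group scheme, $Y\subset H$, and $W\subset\T_H\subset\T_Y$.

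\smallskip\noindent
\emph{Step 3: a twisted Koszul cycle on $X/H$.}
Let $\pi:X\to X'=X/H$ and $\cV=\pi_*\cL$. For $\alpha\in\Pic^0(X')$ the space $H^0(\cV\otimes\alpha)$ has one generator $\vt_\alpha$, and the higher cohomology of $\cV\otimes\alpha$ vanishes. Write $\vt$ for the generator corresponding to the trivial bundle. Then $\pi^*\cV=\cA_H$ and $\pi^*\vt=s_H$.

Let $\cW'$ be the cohomology at $\Lambda^2\cV$ of the Koszul complex of $\vt$. By (C), the sheaf $\pi^*\cW'=\cExt^2(\cO_{\T_H},\cO)$ contains the dualizing sheaf of a reduced irreducible component of $W$. Lemma~\ref{nonvan} gives $a\ne0$ with
\[
H^0(X',\cW'\otimes\pi_*P_a)=H^0(X,\pi^*\cW'\otimes P_a)\ne0 .
\]
The bundle $\pi_*P_a$ is an iterated extension of line bundles $\alpha\in\Pic^0(X')$ with $\pi^*\alpha\cong P_a$. Hence $H^0(\cW'\otimes\alpha)\ne0$ for some non-trivial $\alpha$. Since $H^1(\cV\otimes\alpha)=H^2(\alpha)=0$, we can lift a non-zero section and obtain
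\begin{equation}\label{cycle}
\eta\in H^0(\Lambda^2\cV\otimes\alpha),\qquad\vt\wedge\eta=0,\qquad\eta\notin k\cdot\vt\wedge\vt_\alpha .
\end{equation}
Note that $\vt\wedge\vt_\alpha\ne0$, by (C) and the vanishing of $H^0(\alpha)$.

\smallskip\noindent
\emph{Step 4: for all $\gamma\in\Pic^0(X')$ and $\eta'\in H^0(\Lambda^2\cV\otimes\gamma)$,}
\begin{equation}\label{twist}
\vt\wedge\eta'=0\quad\Longrightarrow\quad\vt_\gamma\wedge\eta'=0 .
\end{equation}
Write $\pi^*\gamma\cong P_b$. The involution $j(z)=-z-b$ descends to an involution $j'$ of $X'$. Choose isomorphisms $j^*\cL\cong\cL\otimes\pi^*\gamma$ and $j'^*\gamma\cong\gamma^{-1}$. They give $j'^*\cV\cong\cV\otimes\gamma$, and pull-back by $j'$ exchanges $\vt$ and $\vt_\gamma$ up to scalars. They also give an automorphism $J$ of $H^0(\cV\otimes\cV\otimes\gamma)$. Embed $\Lambda^2\cV$ in $\cV\otimes\cV$ by $v\wedge w\mapsto v\otimes w-w\otimes v$, which is injective in every characteristic. Pulling back the relation $\vt\wedge\eta'=0$, we get $\vt_\gamma\wedge J\eta'=0$.

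Let $\iota$ be the exchange of the two factors $\cV$. Identify $X\times H$ with $X\times_{X'}X$ by $(z,h)\mapsto(z,z+h)$. Then
\[
H^0(X',\cV\otimes\cV\otimes\gamma)=H^0(X\times H,\cL\otimes\cL_{b+h}),
\]
and $\iota J$ is induced by a lift of the involution $(z,h)\mapsto(-z-b-h,h)$ to this line bundle. Two lifts differ by a unit of $\cO(H)$. By Lemma~\ref{even}, applied over $T=H$, the map $\iota J$ is multiplication by such a unit.

The section $\vt\otimes\vt_\gamma$ is an eigenvector of $\iota J$ with eigenvalue in $k$. It is non-zero on every fibre over $H$, so its annihilator in $\cO(H)$ is zero. Hence the unit is a constant. Since $\iota\eta'=-\eta'$, we conclude that $J\eta'$ is a non-zero scalar times $\eta'$. This proves \eqref{twist}.

\smallskip\noindent
\emph{Step 5: construction of $\cD$.}
By \eqref{cycle} and \eqref{twist}, the section $\eta$ is proportional to $\vt\wedge\vt_\alpha$ at the generic point. Both are therefore sections of one saturated invertible subsheaf $\cN\subset\Lambda^2\cV\otimes\alpha$, and $h^0(\cN)\ge2$. So the line bundles $t_x^*\cN\otimes\cN^{-1}$ form a non-zero abelian subvariety $\hat B\subset\Pic^0(X')$.

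For $\rho\in\hat B$ the bundle $\cN\otimes\rho$ is a translate of $\cN$, and so has a non-zero section. This is a section of $\Lambda^2\cV\otimes\alpha\rho$ which is generically proportional to $\vt\wedge\vt_\alpha$. Applying \eqref{twist} to it gives
\[
\vt_{\alpha\rho}\wedge\vt\wedge\vt_\alpha=0\qquad\text{for all }\rho\in\hat B .
\]

View each $\vt_\delta$ as a subsheaf $\delta^{-1}\subset\cV$. If $\pi^*\gamma\cong P_b$, an isomorphism $\cL_b\cong\cL\otimes\pi^*\gamma$ induces $t_{\pi(b)}^*\cV\cong\cV\otimes\gamma$, and this takes $\vt_\delta$ to $\vt_{\delta\gamma}$ for every $\delta$. Taking $\gamma=\alpha^{-1}$, we see that the $\vt_\rho$, for $\rho\in\hat B$, generate a subsheaf of rank at most two. Taking $\gamma\in\hat B$, we see that these isomorphisms preserve that subsheaf.

On $X$ they become isomorphisms $t_b^*\cA_H\cong\cA_H\otimes P_b$. These are $\cO(H)$-linear, since they come from isomorphisms of line bundles on $X\times H$. So they pass to the quotient $\cA=\cA_H\otimes_{\cO(H)}\cO(Y)$. Let $\Pi\subset\cA$ be the saturation of the subsheaf generated by the images of the $\vt_\rho$. Let $B\ne0$ be the image of $\hat B$ in $\Pic^0(X)=X$. Then $\Pi$ contains $s$, has rank at most two, and satisfies
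\[
t_b^*\Pi\cong\Pi\otimes P_b\qquad\text{for }b\in B(k).
\]
If $\Pi$ had rank one it would be $\cO\cdot s$, and $P_b$ would be trivial for all $b\in B(k)$. So its rank is two, and $\cD=\det\Pi\subset\cS$ satisfies (II).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{nonvan}]
Let $d=\dim W$. Choose a prime $e\ne p$ with $e\ge\max(3,g)$, and put $N=e^2$. For $n$ prime to $p$ the scheme $W_n=[n]^{-1}W$ is reduced, and its dualizing sheaf is $\omega_n=[n]^*\omega_W$. We estimate $h^0(\omega_n\otimes\cL^N)$ in two ways.

Let $f:W_n\to\mathbb P^d$ be a finite projection defined by sections of $\cL^e$. Its degree is at least $n^{2(g-d)}$. Let $F$ be the Frobenius. The trace $F^r_*f_*\omega_n\to f_*\omega_n$ is generically surjective, since $W_n$ is reduced. For $r\gg0$ and $1\le i\le d$, Serre vanishing gives
\[
H^i\big((F^r_*f_*\omega_n)(e-i)\big)=H^i\big(f_*\omega_n(p^r(e-i))\big)=0 .
\]
So $(F^r_*f_*\omega_n)(e)$ is globally generated, by Castelnuovo--Mumford regularity. Hence $f_*\omega_n(e)$ is generated by its sections at the generic point, where it has rank $\deg f$. Therefore
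\begin{equation}\label{lower}
h^0(\omega_n\otimes\cL^N)\ge n^{2(g-d)} .
\end{equation}

Now let $\Phi$ be the Fourier--Mukai transform and $K=R\mathcal Hom(\Phi\omega_W,\cO)$. The complex $K$ has cohomology in degrees $\le0$, and the fibre of $\mathcal H^0(K)$ at $a$ is dual to $H^0(\omega_W\otimes P_a)$. By \cite[\S3]{Muk} we have $\Phi\circ[n]_*=[n]^*\circ\Phi$ and $\Phi(\cL^{-N})=E[-g]$, where $[N]^*E\cong(\cL^N)^{\oplus N^g}$. Take $n=Nl$ with $l$ prime to $p$. Since $[n]$ is \'etale and $\Phi$ is an equivalence,
\[
H^0(\omega_n\otimes\cL^N)=\Hom([n]_*\cL^{-N},\omega_W)=\Hom([n]^*E[-g],\Phi\omega_W).
\]
By Serre duality this space has dimension $N^g\,h^0(K\otimes\cL^{Nl^2})$. For $l\gg0$ this equals $N^g\,h^0(\mathcal H^0(K)\otimes\cL^{Nl^2})$. If the lemma were false, $\mathcal H^0(K)$ would have finite length and this number would be bounded. That contradicts \eqref{lower}.
\end{proof}

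\section{The proof of the Theorem}\label{S2}

We first translate the equations of $C_Y$ into the language of syzygies. Over any base, a \emph{syzygy at} $q\in X(T)$ is a map $\tau:\cL_q\to\Lambda^2\cA_T$ with $s\wedge\tau=0$. We call it \emph{primitive} if it is non-zero on every fibre of $X_T\to T$.

\begin{lemma}\label{syz}
\begin{enumerate}
\item[(i)] Over any base, $q\in C_Y(T)$ if and only if there is, locally on $T$, a primitive syzygy at $q$. Moreover $Y\subset C_Y$.
\item[(ii)] Over $k$, the syzygies at a point $q\in C_Y(k)$ form a space of dimension one. A generator $\tau_q$ does not vanish along any divisor.
\item[(iii)] Over $k$, a subscheme $D$ of length two fails to impose independent conditions on $\cL\otimes\cL_x$ if and only if $x=-\sigma(D)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $x=q-\sigma$. On $X\times X$ the product $\te(z+y)\te(z-x-y)$ is a section of $(\cL\otimes\cL_{-x})\boxtimes(\cL\otimes\cL_x)$. By (A) it identifies the spaces of sections of the two factors as duals of each other, over any base. A functional $c$ on the target of \eqref{restr} defines a map
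\[
\tau_c:\cA\to\cL\otimes\cL_{-x},\qquad f\mapsto c_y\big(f(z,y)\,\te(z-x-y)\big).
\]
By duality for the finite map $X\times Y\to X$, and because a translate of $\cL$ has only one section, $c\mapsto\tau_c$ is bijective. We have $\tau_c(s)=0$ exactly when $c$ kills the image of \eqref{restr}. Since $\Lambda^2\cA=\cA^\vee\otimes\cL^3\otimes P_\sigma$, this identifies the syzygies at $q$ with the functionals on the cokernel of \eqref{restr}.

The same computation applies to $D$. There the maps killing $s_D$ are those which factor through $s_D\wedge\,\cdot\,:\cA_D\to\det\cA_D$. They form the space $H^0(P_{-x-\sigma(D)})$, which proves (iii).

Over $k$, the scheme $Y$ has finitely many subschemes $D$ of length two, and each $\T_D$ has codimension two. Fix $y_0\in Y(k)$ and take $z$ general in $\T-y_0$. As functions of $y$, each of $\te(z+y)$ and $\te(z-x-y)$ vanishes on a subscheme of $Y$ of length at most one. So their product vanishes at $y_0$ but not on all of $Y$. As $\cL\otimes\cL_x$ has no base points, \eqref{restr} has rank at least two.

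Over any base the cokernel of \eqref{restr} is therefore locally cyclic. The $3\times3$ minors vanish if and only if it is invertible, that is, if and only if it locally surjects onto $\cO_T$. This gives the first assertion of (i) and the first assertion of (ii). For $y\in Y(T)$, composing the inclusion $\cL_y\subset\cA_T$ of \eqref{resid} with $s\wedge\,\cdot\,$ gives a primitive syzygy at $y$. Hence $Y\subset C_Y$.

Finally, $\tau_c$ vanishes at $z$ only if $\te(z-x-y)$ vanishes on the scheme-theoretic support of $c$. That support has length at least two, because there are no base points. So $z-x$ lies in $-\T_D$ for some $D$, which is a condition of codimension two.
\end{proof}

We now work over $k$. For $q\in C_Y(k)$ put $\cG_q=\cS\otimes\cL_q^{-1}$. Let $[\,\cdot\,,\cdot\,]:\cS\times\cS\to\det\cS$ be the determinant pairing. By Lemma~\ref{syz}(ii) we have an exact sequence
\begin{equation}\label{serre}
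0\to\cO\xrightarrow{\ \tau_q\ }\cG_q\xrightarrow{\ [\tau_q,\,\cdot\,]\ }I_{Z_q}\otimes\cL_{\sigma-2q}\to0,
\end{equation}
where $Z_q$ has codimension at least two.

\begin{lemma}\label{bracket}
Let $\tau_r$ be a primitive syzygy at $r\in C_Y(T)$. Then, locally on $T$,
\[
[\tau_q,\tau_r]=u\cdot\te_{\sigma-q-r},
\]
where $u\in\cO_T$ generates the ideal of $\{r=q\}$. In particular $C_Y$ has embedding dimension at most one at every point.
\end{lemma}

\begin{proof}
The bracket is a section of $\cL_{\sigma-q-r}$, so it has the stated form for some $u$. On the subscheme $\{u=0\}$, the map $\tau_r$ factors through $\tau_q$, by \eqref{serre}. The resulting map $\cL_r\to\cL_q$ is non-zero on every fibre, so it is an isomorphism and $r=q$. Conversely, on $\{r=q\}$ the syzygy $\tau_r$ is a multiple of $\tau_q$, and $u=0$. For the last assertion, take for $T$ a neighbourhood of $q$ in $C_Y$.
\end{proof}

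We write $Y+q\subset C_Y$ if there is a subscheme $\Gamma$ with $Y\subset\Gamma\subset C_Y$ and $I_Y/I_\Gamma\cong k(q)$. If $C_Y\ne Y$, such a point $q$ exists. Let $\ell$ be the numerical class of $\T$. For a subscheme $Z$ of codimension at least two, let $[Z]$ be the numerical class of its codimension two part.

\begin{lemma}\label{nobad}
Assume that $Y+q\subset C_Y$.
\begin{enumerate}
\item[(i)] $Z_q$ has a component of codimension two, and $q-\sigma-Z_q\subset\T_Y$.
\item[(ii)] $[\T_Y]+[Z_q]=\ell^2$.
\item[(iii)] Alternative {\rm(II)} of the Dichotomy does not hold.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose $Z_q$ had no such component. Then \eqref{serre} would split, since $H^1(\cL_{\sigma-2q}^{-1})=0$. So $I_{Z_q}$ would be reflexive, hence trivial, and there would be a second syzygy at $q$. This contradicts Lemma~\ref{syz}(ii).

Apply Lemma~\ref{bracket} to the tautological point $r$ over $T=\Gamma$. The section $u\,\te(z+\sigma-q-r)$ vanishes on $Z_q\times\Gamma$. The annihilator of $u$ in $\cO(\Gamma)$ has length one, so it is the ideal of $Y$. By flatness over $\Gamma$, the section $\te(z+\sigma-q-y)$ vanishes on $Z_q\times Y$. Since $\T$ is symmetric, this is the required inclusion.

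(ii) The cokernel of $\Lambda^2\cA\to\Lambda^3\cA$ is a line bundle on $\T_Y$, and $\ch\cA=3e^\ell$. Hence $\ch_2\cG_q=[\T_Y]-\ell^2/2$. On the other hand, \eqref{serre} gives $\ch_2\cG_q=\ell^2/2-[Z_q]$.

(iii) Suppose $B$ and $\cD$ are as in (II). Put $\nu=c_1(\cD)-\ell$ and $\mu=\ell-\nu$. The homomorphism $X\to\Pic^0(X)$ associated with $\mu$ vanishes on $B$. The quotient of $\cG_q$ by $\cD\otimes\cL_q^{-1}$ is an ideal sheaf $I_{Z'}$ twisted by a line bundle of class $\mu$, with $Z'$ of codimension at least two. Therefore
\[
\nu^2+\mu^2=2\ch_2\cG_q+2[Z']=\big([\T_Y]-[Z_q]\big)+2[Z'] .
\]
By (i) this is the class of an effective cycle, since translations and $-1$ act trivially on numerical classes. On an abelian variety, such a class has non-negative degree on every surface.

Let $B'$ be the complement of $B$ with respect to $\ell$. On $B'\times B$, the class $\ell$ is a sum of classes from the two factors, and $\mu$ comes from $B'$. So for curves $E'\subset B'$ and $E\subset B$ we have
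\[
0\le(\nu^2+\mu^2)\cdot(E'\times E)=2\,(\nu\cdot E')(\ell\cdot E).
\]
Thus $\nu$ is nef on $B'$. It equals $\ell$ on $B$, so it is nef and non-zero on $X$.

A nef class on an abelian variety is the pull-back of an ample class on a quotient, and so is the class of an effective divisor. Hence, for some $r\in X(k)$, there is a non-zero map $\cL_r\to\cD$, and this map vanishes along a non-zero divisor. It is a syzygy at $r$, which contradicts Lemma~\ref{syz}.
\end{proof}

We can now show that the obstructions vanish.

\begin{lemma}\label{obstr}
Let $k=\Fp$ and assume that $Y+q\subset C_Y$. Let $\Omega\subset X$ be an open set whose complement has codimension at least three. Then multiplication by $\tau_q$,
\[
H^1(X,\cO)\longrightarrow H^1(\Omega,\cG_q),
\]
is surjective, with kernel of dimension one.
\end{lemma}

\begin{proof}
By Lemma~\ref{nobad}(iii), alternative (I) holds. By Lemma~\ref{nobad}(i), it gives $\Ext^1(I_{Z_q},\cO)=H^1(\cO)$. Put $\cN=\cL_{\sigma-2q}$. Twisting \eqref{serre} by $\cN^{-1}$, we get
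\[
0\to\cN^{-1}\to\cG_q^\vee\to I_{Z_q}\to0,
\]
where the second map is the transpose of $\tau_q$. Apply $\Hom(\,\cdot\,,\cO)$. Since $h^0(\cG_q)=1$ and $H^1(\cN)=0$, we obtain
\[
0\to H^0(\cN)\to H^1(X,\cO)\to\Ext^1(\cG_q^\vee,\cO)\to0 .
\]
The surjection here factors through the map in the statement, followed by
\[
H^1(\Omega,\cG_q)\hookrightarrow\Ext^1_\Omega(\cG_q^\vee,\cO)=\Ext^1_X(\cG_q^\vee,\cO).
\]
The last equality holds because $\cO$ has depth at least three along $X\setminus\Omega$. As $h^0(\cN)=1$, the lemma follows.
\end{proof}

\begin{lemma}\label{lift}
Let $R$ be an Artin local ring with residue field $k=\Fp$. Let $(X_R,Y_R)$ be a deformation of $(X,Y)$, with sheaf of syzygies $\cS_R$. Assume that
\begin{equation}\label{star}
\cS_R\to\cS\ \text{ is surjective at all points of codimension at most two,}
\end{equation}
and that $Y+q\subset C_Y$. Let $J\subset R$ be a proper ideal killed by the maximal ideal. Then every point of $C_{Y_R}(R/J)$ which reduces to $q$ lifts to $C_{Y_R}(R)$.
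\end{lemma}

\begin{proof}
Let $\Omega$ be the open set on which $\cS_R\to\cS$ is surjective. On $\Omega$ all relations among the components of $s$ lift to $R$, so $\T_{Y_R}$ is flat over $R$ there. It follows that, on $\Omega$, the sheaf $\cS_R$ is flat over $R$ and its formation commutes with base change.

Let $\tau$ be a primitive syzygy at the given point over $R/J$, and choose a lift $\tilde q\in X_R(R)$ of that point. The obstruction to lifting $\tau|_\Omega$ to a section of $\cS_R\otimes\cL_{\tilde q}^{-1}$ lies in $J\otimes H^1(\Omega,\cG_q)$. Changing $\tilde q$ changes $\cL_{\tilde q}$ by an arbitrary class in $J\otimes H^1(X,\cO)$. Up to sign, it changes the obstruction by the product of that class with $\tau_q$. By Lemma~\ref{obstr} we can choose $\tilde q$ so that the obstruction vanishes.

The lifted section extends from $\Omega$ to $X_R$ as a section of the vector bundle $\Lambda^2\cA_R\otimes\cL_{\tilde q}^{-1}$. It is a primitive syzygy, so $\tilde q\in C_{Y_R}(R)$.
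\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The implications (a)$\Rightarrow$(b) and (c)$\Rightarrow$(d) follow from $Y\subset C_Y$.

Assume (d). We claim that $C\subset C_Y$, which gives (a). Locally $Y$ is a sum of three sections of $C$, and $C_Y$ commutes with translation of $Y$. So it is enough to check a closed condition on the fourth fibre power of the universal curve over $\mathcal M_g$. This stack is smooth over $\mathbb Z$, so it suffices to check the condition for complex curves with four distinct points. There it is Fay's trisecant identity \cite{F}. If (c) also holds, the inclusion $C\subset C_Y$ of smooth curves is an equality.

It remains to prove (b)$\Rightarrow$(c). Condition (c) is fppf local on $S$, and $C_Y$ commutes with base change. We may therefore assume that $S$ is affine, that $\cL$ exists, and that $C_Y$ contains a subscheme $\Gamma$ which is finite and free of degree four. These data descend to a ring of finite type over $\mathbb Z$. The conditions that $\T$ have geometrically integral fibres and that $Y$ be curvilinear are open. So we may assume that $S$ is of finite type over $\mathbb Z$. Its closed points then have finite residue fields.

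\smallskip\noindent
\emph{Step 1: the closed fibres.}
Consider the fibre over $k=\Fp$ at a closed point. Here $C_Y\ne Y$, so $Y+q\subset C_Y$ for some $q$. Condition \eqref{star} holds for constant deformations, so $C_Y$ is smooth at $q$ by Lemma~\ref{lift}. Its tangent space is the kernel in Lemma~\ref{obstr}. Hence $C_Y$ contains an irreducible curve $C$. By the last assertion of Lemma~\ref{bracket}, $C$ is smooth and is a connected component of the scheme $C_Y$.

The primitive syzygies at the points of $C$ form a section of $\cS\otimes m^*\cL^{-1}\otimes M$ on $X\times C$, for some line bundle $M$ on $C$. For any $q\in C_Y(k)$, the functions $u$ of Lemma~\ref{bracket} glue to a section $u_q$ of a line bundle $M_q$ on $C$. Restricting to $\{0\}\times C$, we find
\[
M_q\cong M\otimes(\cL\otimes\cL_{q-\sigma})^{-1}|_C .
\]
If $q\in C$, then $M_q\cong\cO_C(q)$ by Lemma~\ref{bracket}. So $M_q$ has degree one for every $q\in C_Y(k)$. Then $u_q$ has a zero, which means that $q\in C$. Thus $C_Y=C$. Moreover
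\[
P_{q-q'}|_C\cong\cO_C(q'-q)\qquad\text{for }q,q'\in C .
\]

Let $f:J(C)\to X$ send $\cO_C(q-q')$ to $q-q'$. The last formula says that $f$, followed by $a\mapsto P_a|_C$, is $-1$. This is the identity which characterizes the canonical polarization \cite[\S6]{Mi}. So $f$ is a closed immersion and $f^*\cL$ is the canonical principal polarization. Hence $J(C)$ is a polarized direct factor of $X$, and it is non-zero because $X$ contains no rational curve. Since $X$ is indecomposable, $f$ is an isomorphism.

\smallskip\noindent
\emph{Step 2: $\T_Y$ has a single point of codimension two, and is reduced there.}
Fix $q\in C$. By Lemma~\ref{bracket}, the section $\te_{\sigma-q-r}$ vanishes on $Z_q$ for all $r\in C\setminus\{q\}$. So a translate of $-Z_q$ lies, as a set, in $\{z\mid z+C\subset\T\}$. By Riemann--Roch this set is a translate of $W_{g-2}(C)$, which is irreducible of class $\ell^2/2$ by Poincar\'e's formula. Lemma~\ref{nobad}(i) now shows that both $Z_q$ and $\T_Y$ contain a subvariety of class $\ell^2/2$. By Lemma~\ref{nobad}(ii), this subvariety, with multiplicity one, is the whole codimension two part of $\T_Y$. Let $w$ be its generic point. Then $w$ is the only associated point of $\cW$, and $\cW_w$ has length one.

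\smallskip\noindent
\emph{Step 3: condition \eqref{star} holds for every $\Spec R\to S$ over our closed point.}
The Koszul relations lift to $R$. By \eqref{kos} and Step 2, it is enough to lift one element of $\cS_w$ whose class in $\cW_w$ is not zero.

Since $\Gamma\subset C_Y$, there is a primitive syzygy over $\Gamma_R$. Near $w$, trivialize $m^*\cL$ and expand this syzygy in an $R$-basis of $\cO(\Gamma_R)$. We obtain four elements of $(\cS_R)_w$. Suppose that all of them have class zero in $\cW_w$. Then the class in $\cW\otimes m^*\cL^{-1}$ of the reduction $\tau$ of the syzygy vanishes on all of $X\times\Gamma_k$.

As $H^1(X\times\Gamma_k,m^*\cL^{-1})=0$, we can then write $\tau=s\wedge h$ with $h\in H^0(X\times\Gamma_k,\cA\otimes m^*\cL^{-1})$. This $h$ is a section of $P_{y-r}$ on $X\times Y\times\Gamma_k$, where $y\in Y$ and $r\in\Gamma_k$. By (B) it is killed by the ideal of $Y\cap\Gamma_k$ in $\cO(\Gamma_k)$. That ideal is not zero, because $\Gamma_k$ has length four. But $\tau$ is non-zero on every fibre over $\Gamma_k$, so its annihilator in $\cO(\Gamma_k)$ is zero. This contradiction proves \eqref{star}.

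\smallskip\noindent
\emph{Step 4: conclusion.}
On a closed fibre, $C_Y$ is a smooth curve containing $Y$, so $Y+q\subset C_Y$ for every $q\in C_Y(k)$. By Step 3, Lemma~\ref{lift} and the infinitesimal criterion, $C_Y\to S$ is smooth at all closed points. It is therefore smooth, and it is proper. Its closed fibres are geometrically connected curves of genus $g$, so all of its fibres are. The homomorphism $J(C_Y)\to X$ is an isomorphism respecting the polarizations on each closed fibre, by Step 1. Hence it is an isomorphism, and it respects the polarizations by rigidity.
\end{proof}

\section{Final remarks}\label{S3}

It remains to derive the two corollaries.

\begin{proof}[Proof of Corollary~\ref{stack}]
A second order germ at the origin is, locally on $S$, the image of a closed immersion $\Spec\cO_S[\e]/(\e^3)\to X$ extending the zero section. For such a germ $\sigma=0$, so $V_Y=C_Y$. The map in the statement is well defined by Theorem~\ref{main}, and $C$ is recovered from its image as $C_Y$.

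Conversely, if $(X,Y,a)$ is in $\mathcal F_g(S)$, then $(C_Y,0,a)$ is in $\mathcal M_{g,2}(S)$ and $J(C_Y)=X$. The scheme $Y$ is contained in the divisor $3\cdot0$ of $C_Y$ and has the same degree, so the two coincide. The two constructions commute with base change and are inverse to each other.
\end{proof}

The same argument identifies two more stacks over $\mathbb Z$. Quadruples of disjoint sections $(0,y_1,y_2,q)$ with $q\in C_{\{0,y_1,y_2\}}$, that is, trisecants, give $\mathcal M_{g,4}$. Third order germs at the origin which lie in $C_Y$, where $Y$ is their truncation to order two, give $\mathcal M_{g,1}$. In particular, an infinitesimal deformation of a Jacobian which carries along one flex, or one trisecant, comes from a deformation of the curve. Hyperelliptic curves are no exception, although the Torelli map is ramified there for $g\ge3$.

\begin{proof}[Proof of Corollary~\ref{any}]
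On a Jacobian of dimension at least two, take $Y=3p$ and $2b=q-p\ne0$. Then $\kappa$ embeds $b+Y$ in a line, by Theorem~\ref{main} and Lemma~\ref{syz}(iii). On an elliptic curve, a general germ will do. This proves the ``if'' part and the last assertion.

For the converse, write $(A,L)$ as a product of indecomposable polarized abelian varieties. The map given by $|L^2|$ factors through a Segre embedding. A line meeting a Segre variety in length at least three lies on it, and is then parallel to one factor. So we may assume that $(A,L)$ is indecomposable. Let $Y$ be the subscheme embedded in a line; it is curvilinear.

If $h^0(L)=1$ and $\dim A=1$ there is nothing to prove. If $h^0(L)=1$ and $\dim A\ge2$, write $L^2=\cL\otimes\cL_x$. Then $x+\sigma\in C_Y$, and $x+\sigma\notin Y$ by Lemma~\ref{syz}(iii). So Theorem~\ref{main} applies. We now suppose that $h^0(L)\ge2$ and reach a contradiction.

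First, $|L|$ has no fixed divisor. This is the usual decomposition argument. Suppose $L=M+F$, with moving part $M\ne0$ and fixed part $F\ne0$. Then $M$ is the pull-back of an ample bundle $\bar M$ on a non-zero quotient $A/B$, and $\chi(L)=\chi(\bar M)$. With $n=\dim A$,
\[
\chi(L)=\sum_i\frac{M^iF^{n-i}}{i!\,(n-i)!}.
\]
All terms are non-negative, and the term with $i=\dim A/B$ equals $\chi(\bar M)\chi(L|_B)$. If $B=0$, the term with $i=n-1$ is also positive, which is impossible. So $B\ne0$ and $L|_B$ is principal. Then $B$ splits off, contrary to indecomposability.

Let $c\ne0$ be a functional on $H^0(Y,L^2)$ killing $H^0(A,L^2)$. Since $Y$ is embedded, $c$ is not supported on a smaller subscheme. So for every $z$ it defines a perfect pairing between the three-dimensional spaces $H^0(Y,t_z^*L)$ and $H^0(Y,t_{-z}^*L)$. The images of $H^0(A,L)$ in these two spaces are orthogonal. Hence they have dimension one for general $z$.

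It follows that the ratios of sections of $L$ are invariant under translation by some non-zero point $v$ of $A(k)$ or of $A(k[\e]/\e^2)$, determined by a subscheme of length two of $Y$. The quotient $t_v^*f/f$ is then independent of $f\in H^0(L)\setminus\{0\}$. Since there is no fixed divisor, it trivializes $t_v^*L\otimes L^{-1}$. So $v$ lifts to an element of the theta group of $L$ which acts trivially on $H^0(L)$. This contradicts the non-degeneracy of the commutator pairing \cite[\S23]{Mum}.
\end{proof}

Nothing is lost by assuming $Y$ curvilinear. If a subscheme of length three is not curvilinear, every functional on it is supported on a subscheme of length at most two, and Lemma~\ref{syz}(iii) accounts for all failures of \eqref{restr} to be surjective. On the other hand, indecomposability cannot be dropped from Theorem~\ref{main}, since the product of a Jacobian with any principally polarized abelian variety has flexes.

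\begin{thebibliography}{AKM}

\bibitem[ACP]{ACP} E. Arbarello, G. Codogni and G. Pareschi, \emph{Characterizing Jacobians via the KP equation and via flexes and degenerate trisecants to the Kummer variety: an algebro-geometric approach}, J. Reine Angew. Math. 777 (2021), 251--271; updated version, arXiv:2009.14324.

\bibitem[AD]{AD} E. Arbarello and C. De Concini, \emph{Another proof of a conjecture of S. P. Novikov on periods of abelian integrals on Riemann surfaces}, Duke Math. J. 54 (1987), 163--178.

\bibitem[AKM]{AKM} E. Arbarello, I. Krichever and G. Marini, \emph{Characterizing Jacobians via flexes of the Kummer variety}, Math. Res. Lett. 13 (2006), 109--123.

\bibitem[D]{D} O. Debarre, \emph{Trisecant lines and Jacobians, II}, Compositio Math. 107 (1997), 177--186.

\bibitem[F]{F} J. Fay, \emph{Theta functions on Riemann surfaces}, Lecture Notes in Math. 352, Springer, 1973.

\bibitem[G]{G} R. C. Gunning, \emph{Some curves in abelian varieties}, Invent. Math. 66 (1982), 377--389.

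\bibitem[H]{H} C. D. Hacon, \emph{Singularities of pluri-theta divisors in char $p>0$}, Adv. Stud. Pure Math. 65 (2015), 117--122.

\bibitem[HJ]{HJ} S. Huang and Z. Jiang, \emph{GV-subschemes and hyperelliptic Jacobians}, arXiv:2611.15799.

\bibitem[Ke]{Ke} D. S. Keeler, \emph{Fujita's conjecture and Frobenius amplitude}, Amer. J. Math. 130 (2008), 1327--1336.

\bibitem[K1]{K1} I. Krichever, \emph{Integrable linear equations and the Riemann--Schottky problem}, in Algebraic geometry and number theory, Progr. Math. 253, Birkh\"auser, 2006, 497--514.

\bibitem[K2]{K2} I. Krichever, \emph{Characterizing Jacobians via trisecants of the Kummer variety}, Ann. of Math. 172 (2010), 485--516.

\bibitem[LT]{LT} L. Lombardi and S. Tirabassi, \emph{Deformations of minimal cohomology classes on abelian varieties}, arXiv:1410.7986.

\bibitem[Ma]{Ma} G. Marini, \emph{Inflectionary tangents to the Kummer variety and the Schottky problem}, Math. Ann. 309 (1997), 483--490.

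\bibitem[MP]{MP} F. Meng and M. Popa, \emph{The generic vanishing conjecture and singularities of theta divisors}, arXiv:2611.24361.

\bibitem[Mi]{Mi} J. S. Milne, \emph{Jacobian varieties}, in Arithmetic geometry, Springer, 1986, 167--212.

\bibitem[Muk]{Muk} S. Mukai, \emph{Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves}, Nagoya Math. J. 81 (1981), 153--175.

\bibitem[Mum]{Mum} D. Mumford, \emph{Abelian varieties}, Oxford University Press, 1974.

\bibitem[S]{S} T. Shiota, \emph{Characterization of Jacobian varieties in terms of soliton equations}, Invent. Math. 83 (1986), 333--382.

\bibitem[W]{W} G. E. Welters, \emph{A criterion for Jacobi varieties}, Ann. of Math. 120 (1984), 497--504.

\end{thebibliography}

\end{document}
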